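\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem*{rem*}{Remark}

\newcommand{\oo}{\mathfrak{O}}
\newcommand{\p}{\mathfrak{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\w}{\varpi}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\Hom}{\operatorname{Hom}}
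\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\re}{\operatorname{Re}}

\title{Kirillov models and essential Whittaker functions\\ for $GL(n)\times GL(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the restrictions to $GL(m,F)$ of the Whittaker functions of a generic representation of $GL(n,F)$ are characterised by the poles of their Rankin-Selberg integrals. We also construct essential Whittaker functions for twists of arbitrary ramification, and prove that every nonarchimedean Rankin-Selberg $L$-factor is a single integral.

\medskip\noindent Mathematics Subject Classification: 22E50, 11F70.
\end{abstract}

\section*{Introduction}

Throughout, $F$ is a nonarchimedean local field, with ring of integers $\oo$, maximal ideal $\p=\w\oo$ and residue field of cardinality $q$. We write $G_n=GL(n,F)$, $K_n=GL(n,\oo)$ and $\nu=|\det|$, and we embed $G_m$ in $G_n$ by $g\mapsto\diag(g,I_{n-m})$. Let $\eta=(0,\dots,0,1)$, and let $K_n(c)$ be the group of $k\in K_n$ with $\eta k\equiv\eta$ modulo $\p^c$. The upper triangular Borel subgroup has unipotent radical $N_n$ and modulus character $\delta_n$. An additive character $\theta$ of conductor $\oo$ defines as usual a non degenerate character $\theta$ of $N_n$. We put $X=q^{-s}$.

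Let $\pi$ and $\xi$ be representations of Langlands' type of $G_n$ and $G_m$, for instance generic ones. For $W$ and $W'$ in the Whittaker models $W(\pi,\theta)$ and $W(\xi,\theta^{-1})$, we have the Rankin-Selberg integrals $I(W,W',s)$ if $m<n$, and $I(W,W',\Phi,s)$, with $\Phi\in C_c^\infty(F^n)$, if $m=n$. By its definition in \cite{JPS2}, the factor $L(\pi,\xi,s)$ is a finite sum of such integrals.

Suppose that $\pi$ is generic. Its essential Whittaker function $W_\pi^{ess}$ (\cite{JPS}, \cite{J}) satisfies $I(W_\pi^{ess},W_\xi^0,s)=L(\pi,\xi,s)$ for all \emph{unramified} $\xi$ of $G_{n-1}$, where $W^0_\xi$ is the normalised spherical function. Write $L(\pi,s)=\prod_{i}(1-\alpha_iX)^{-1}$ with $\alpha_i\neq 0$, and let $\alpha(\pi)$ be the multiset of the $\alpha_i$. The main theorem of Matringe's paper \cite{M} (see also \cite{Mi}) says that one particular function on $G_{n-1}$ extends to an element of $W(\pi,\theta)$, which is then $W_\pi^{ess}$. This function is right $K_{n-1}$-invariant, and for $\kappa\in\Z^{n-1}$,
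\begin{equation}\label{formule}
W_\pi^{ess}(\diag(\w^\kappa,1))=
\begin{cases}\delta_n^{1/2}(\diag(\w^\kappa,1))\,s_\kappa(\alpha(\pi))&\text{if $\kappa$ is a partition,}\\ 0&\text{otherwise,}\end{cases}
\end{equation}
where $s_\kappa$ is the Schur polynomial. Matringe deduces that $W_\pi^{ess}$ is a test vector for the unramified representations of every $G_m$ with $m<n$.

In this paper we determine \emph{all} the functions on $G_m$ which extend to elements of $W(\pi,\theta)$, and we remove the hypothesis that $\xi$ is unramified.

Put $G_m^{(k)}=\{g\in G_m:\nu(g)=q^{-k}\}$. Let $\cL_m$ be the space of functions $\varphi$ in the smooth induced representation $Ind_{N_m}^{G_m}(\theta)$ whose restriction to $G_m^{(k)}$ has compact support modulo $N_m$ for all $k$, and is zero for $k\ll0$. For $\varphi\in\cL_m$ and $W'\in Ind_{N_m}^{G_m}(\theta^{-1})$, we have the formal Laurent series
$$\Psi(\varphi,W',X)=\sum_kX^k\int_{N_m\backslash G_m^{(k)}}\varphi(g)W'(g)\,dg.$$
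For $m<n$, let $\cK_m(\pi)$ be the space of the functions $\nu^{(m-n)/2}W_{|G_m}$, for $W\in W(\pi,\theta)$. Thus $\cK_{n-1}(\pi)$ is the Kirillov model of $\pi$, up to a twist. Let $\cK_n(\pi)$ be the span of the functions $W(g)\Phi(\eta g)$. These are subspaces of $\cL_m$, and on them $\Psi$ is the Rankin-Selberg integral.

\begin{thmi}\label{A}
Let $\pi$ be a representation of Langlands' type of $G_n$, let $1\leq m\leq n$, and let $\varphi\in\cL_m$. Then $\varphi$ belongs to $\cK_m(\pi)$ if and only if
$$\Psi(\varphi,W',X)\in L(\pi,\xi,s)\,\C[X^{\pm1}]$$
for every irreducible tempered representation $\xi$ of $G_m$ and every $W'\in W(\xi,\theta^{-1})$.
\end{thmi}

For $n=2$ and $m=1$, this is the classical description of the Kirillov model. Formula (\ref{formule}) follows from Theorem \ref{A} and Cauchy's identity, as a special case of Corollary \ref{corformule}.

The representations of Langlands' type fall into components, which are affine varieties, and the unramified representations of $G_m$ form one of them. In Section \ref{families} we attach to every $\xi$ a function $W_\xi^0\in W(\xi,\theta^{-1})$, which is a translate of a vector in the Schneider-Zink type of $\xi$. It varies regularly on each component, and it is the normalised spherical function when $\xi$ is unramified.

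\begin{thmi}\label{B}
Let $\pi$ be a representation of Langlands' type of $G_n$, and let $c\geq0$. There is $W\in W(\pi,\theta)$ such that
$$I(W,W_\xi^0,s)=L(\pi,\xi,s)$$
for every $m<n$ and every representation $\xi$ of Langlands' type of $G_m$ of conductor at most $c$.
\end{thmi}

The case $c=0$ is that of \cite{M}. The theorem becomes false if $W_\xi^0$ is replaced by the newform of $\xi$ (Remark \ref{counter}), although for one generic $\xi$ at a time the newform can be used (Corollary \ref{cornew}). In equal rank we obtain the following.

\begin{thmi}\label{C}
Let $\pi$ be a representation of Langlands' type of $G_n$, and let $\lambda$ be a component of $G_n$. There are $W\in W(\pi,\theta)$, $\Phi\in C_c^\infty(F^n)$ and a regular family $(W'_\xi)_{\xi\in\lambda}$ such that $I(W,W'_\xi,\Phi,s)=L(\pi,\xi,s)$ for every $\xi\in\lambda$.
\end{thmi}

In particular, the $L$-factor of any pair of irreducible representations, which is that of the corresponding representations of Langlands' type, is a single integral. This settles the existence of strong test vectors, in the terminology of \cite{HJ}, over nonarchimedean fields. Theorems \ref{B} and \ref{C} are existence statements: apart from Corollary \ref{corformule}, we do not obtain formulas for the test vectors.

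Explicit test vectors are known for several classes of pairs. Kim \cite{Ki} treats $m=n$ with one representation unramified, and most pairs for $GL(2)\times GL(2)$. Kurinczuk and Matringe treat cuspidal pairs in \cite{KM} (see also Groutides \cite{G}). In \cite{KM2} they prove extension theorems for Whittaker functions, and treat discrete series, with $W'$ taken in a larger space than the Whittaker model. Karameris \cite{Kar} treats Iwahori-spherical pairs with compatible parahoric levels. For general generic pairs with $m<n$, Booker, Krishnamurthy and Lee \cite{BKL} obtain as a single integral the naive $L$-factor, which is a polynomial multiple of the true one. Nelson's contribution to \cite{FP} gives a vector whose unipotent translates have nonzero integrals against all generic representations of $G_{n-1}$. As for Theorem \ref{A}, the closest results that we know are Delorme's Paley-Wiener theorem for compactly supported Whittaker functions \cite{D}, and Chan's theorem \cite{Ch} on the multiplicity one and the vanishing of higher Ext groups for standard modules of $G_n\times G_{n-1}$.

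\begin{rem*}
Our starting point is Jacquet's argument in \cite{J}: the normalised integrals against $W_\xi^0$ form an ideal, which has no zero because $W_\xi^0$ generates $\xi$. We run it on every component with the help of the types of Schneider and Zink \cite{SZ}. The difficulty in Theorem \ref{A} is that different components interact along their reducibility hypersurfaces. We treat the components one after the other, starting from those with the longest segments, and we reduce each step to a computation in codimension one. This filtration is modelled on the standard filtrations of affine highest weight categories (\cite{Kat}, \cite{Kl}), and was suggested by Chan's theorem. We use neither in the proofs.
\end{rem*}

\section{Preliminaries}

We collect here the known results that we use, and then define the functions $W_\xi^0$. Representations are smooth and complex. When $m$ is fixed, we write $G$, $K$, $N$ and $G^0$ for $G_m$, $K_m$, $N_m$ and $G_m^{(0)}$. For $y$ a unit of a commutative $\C$-algebra, $\chi_y$ is the character equal to $y^k$ on $G_m^{(k)}$, so that $\nu^s=\chi_X$.

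\subsection{Segments and representations of Langlands' type}

As in \cite{M}, we identify a segment $\D=[\rho,\nu\rho,\dots,\nu^{l-1}\rho]$, with $\rho$ irreducible cuspidal, with the essentially square integrable quotient of the normalised induced representation $\rho\times\dots\times\nu^{l-1}\rho$. Its length is $l$, its cuspidal line is $\nu^\Z\rho$, and it is a representation of $G_{\deg\D}$. Let $\re(\D)$ be the real number such that $\nu^{-\re(\D)}\D$ is unitary. We use the words ``linked'' and ``precedes'' as in \cite{Z}.

A product of segments is irreducible if and only if no two of them are linked, and it is then independent of their order. These irreducible products are the generic representations (\cite{Z}, Theorem 9.7). The irreducible tempered representations are the products of unitary segments.

A product $\xi=\D_1\times\dots\times\D_t$ is of \emph{Langlands' type} if $\re(\D_1)\geq\dots\geq\re(\D_t)$. Its isomorphism class depends only on the multiset of the $\D_i$. The representation $\tilde\xi=\D_t^\vee\times\dots\times\D_1^\vee$ is also of Langlands' type, and has the same composition factors as $\xi^\vee$. If $l_i$ is the length of $\D_i$, we put
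$$d(\xi)=\sum_i\frac{l_i(l_i+1)}2.$$

\begin{prop}[\cite{Z}, \cite{Ro}]\label{langlands}
A representation $\xi$ of Langlands' type has a unique irreducible quotient $Q(\xi)$. It occurs once in $\xi$, and $Q(\xi)^\vee=Q(\tilde\xi)$. Every other composition factor is of the form $Q(\xi')$, where $\xi'$ is obtained from $\xi$ by replacing, one or more times, two linked segments by their union and their intersection. In particular $d(\xi')>d(\xi)$.
\end{prop}

We denote by $\br$ the normalised Jacquet functor from $G_m$ to a Levi subgroup $G_{m_1}\times\dots\times G_{m_h}$, with respect to the \emph{lower} triangular parabolic subgroup. It is exact, and by Bernstein's second adjunction it is right adjoint to the product (see \cite{Re}). By the geometric lemma of \cite{BZ} and Section 9 of \cite{Z}, the module $\br(\D_1\times\dots\times\D_t)$ has a filtration with graded pieces
\begin{equation}\label{geom}
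\bigotimes_{j=1}^h(\D_{1j}\times\dots\times\D_{tj}).
\end{equation}
There is one graded piece for each way of cutting every $\D_i$ into consecutive, possibly empty, segments $\D_{i1},\dots,\D_{ih}$, listed from the lowest to the highest, with $\sum_i\deg\D_{ij}=m_j$. This remains true when the $\D_i$ are twisted by characters $\chi_y$ with values in a commutative $\C$-algebra.

\subsection{Components and types}\label{components}

Two representations of Langlands' type are in the same \emph{component} if their segments agree up to order and unramified twists. The integer $d(\xi)$ and the restriction of $\xi$ to $K$ depend only on the component $\lambda$ of $\xi$. So does the conductor, which is the least $c$ with $\xi^{K_m(c)}\neq0$. Only finitely many components have nonzero vectors fixed by a given compact open subgroup (\cite{B}).

In each class of segments modulo unramified twists, choose a segment $\D$, and let $f$ be the number of $y\in\C^*$ such that $\chi_y\D\simeq\D$. We call $y^f$ the \emph{coordinate} of $\chi_y\D$. The ring $A_\lambda$ of regular functions on $\lambda$ consists of the Laurent polynomials in the coordinates of the segments which are symmetric in the segments of each class. It is factorial, its maximal ideals are the points of $\lambda$, and it is generated by the power sums, with exponents in $\Z$, of the coordinates in each class. The generic representations form a dense open subset of $\lambda$.

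To a point $\xi=\D_1\times\dots\times\D_t$ of $\lambda$ we attach the following \emph{chart}. Put $T=(\C^*)^t$ and $B=\C[T]$. For $x\in T$, let
$$I_x=\chi_{x_1}\D_1\times\dots\times\chi_{x_t}\D_t,$$
and let $\xi_x\in\lambda$ be the representation of Langlands' type with the same segments. Thus $I_1=\xi$. The fibres of $x\mapsto\xi_x$ are the orbits of a finite group $\mathfrak S$ of automorphisms of the variety $T$, and $A_\lambda=B^{\mathfrak S}$. Taking for the $x_i$ the coordinate functions of $T$, we get a $B[G]$-module $\bI$ with fibres $I_x$, and likewise its dual $\bI^\vee$, with fibres $I_x^\vee$. As $K$-modules, $\bI=\xi\otimes B$ and $\bI^\vee=\xi^\vee\otimes B$.

\begin{prop}[\cite{SZ}, Section 6; see also \cite{Sh}, Section 3]\label{types}
For each component $\lambda$, there is an irreducible representation $\sigma_\lambda$ of $K$ which occurs exactly once in the members of $\lambda$, and which occurs in those of a component $\mu\neq\lambda$ only if $d(\mu)<d(\lambda)$. If all segments of $\lambda$ have length one, then $\sigma_\lambda$ occurs in no other component. For the unramified component, $\sigma_\lambda$ is trivial.
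\end{prop}

In these references the condition on $\mu$ is that it has the same inertial cuspidal support as $\lambda$, and that its segment lengths are smaller for the dominance order. This implies the above. By Proposition \ref{langlands}, the copy of $\sigma_\lambda$ in $\xi\in\lambda$ survives in $Q(\xi)$, so that each of its nonzero vectors generates $\xi$.

\subsection{Whittaker models and $L$-factors}

A product of segments has a unique Whittaker functional up to scalars. If $\xi$ is of Langlands' type, then $\xi\simeq W(\xi,\theta^{-1})$, and the elements of this model are determined by their restrictions to $G_{m-1}$ (\cite{JS2}, see also \cite{MM}). In a chart, the $(N,\theta^{-1})$-coinvariants of $\bI$ are isomorphic to $B$, by the formula of \cite{BZ} for the derivatives of a product. Hence each $v\in\bI$ has a Whittaker function $W_v:G\to B$. For every $x\in T$, its specialisation $W_{v,x}$ is the Whittaker function of $v(x)\in I_x$ for a nonzero functional.

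We give $N\backslash NK$ volume one. The series $\Psi$ satisfies
\begin{equation}\label{equiv}
\Psi(\varphi,\chi_yW',X)=\Psi(\varphi,W',yX),\qquad \Psi(g\varphi,gW',X)=\chi_X(g)^{-1}\Psi(\varphi,W',X),
\end{equation}
where $G$ acts by right translation. Lemme 3.2 of \cite{JPS}, applied to the restriction of $\varphi$ to each $G_m^{(k)}$, gives the following.

\begin{prop}\label{complete}
If $\varphi\in\cL_m$ and $\Psi(\varphi,W',X)=0$ for all generic $\xi$ and all $W'\in W(\xi,\theta^{-1})$, then $\varphi=0$.
\end{prop}

\begin{df}\label{dfL}
Let $E$ be a function on the representations of Langlands' type of $G$ which is regular on each component. A $G$-submodule $M$ of $\cL_m$ \emph{has $L$-factor $1/E$} if, for every $\xi$ of Langlands' type, the series $E(\chi_X\xi)\Psi(\varphi,W',X)$, for $\varphi\in M$ and $W'\in W(\xi,\theta^{-1})$, span $\C[X^{\pm1}]$.
\end{df}

By Theorem 2.7 and Proposition 9.4 of \cite{JPS2}, the Rankin-Selberg integrals of two representations of Langlands' type span $L(\pi,\xi,s)\C[X^{\pm1}]$, and $L(\pi,\xi,s)$ is the product of the $L$-factors of the pairs of segments. Hence $\cK_m(\pi)$ has $L$-factor $1/E$, with $E(\xi)=1/L(\pi,\xi,0)$. This is the only property of $\cK_m(\pi)$ used in the proof of Theorem \ref{A}. The submodule $\cS_m\subset\cL_m$ of functions with compact support modulo $N$ has $L$-factor $1$.

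\subsection{Regular families of Whittaker functions}\label{families}

\begin{df}
A \emph{regular family} on $\lambda$ is a family of functions $W_\xi\in W(\xi,\theta^{-1})$, $\xi\in\lambda$, all fixed by one open subgroup, such that $\xi\mapsto W_\xi(g)$ belongs to $A_\lambda$ for all $g\in G$, and $W_{\chi_y\xi}=\chi_yW_\xi$ for all $y\in\C^*$.
\end{df}

\begin{LM}\label{section}
Let $e$ be an idempotent of the Hecke algebra of $K$ which has rank one on the members of $\lambda$. There are generators $W_\xi$ of the lines $eW(\xi,\theta^{-1})$, and an integer $k$, such that $\xi\mapsto W_\xi(g)$ is regular for all $g$, and $W_{\chi_y\xi}=y^k\chi_yW_\xi$.
\end{LM}
\begin{proof}
In the chart at $\xi$, let $v$ generate the $B$-module $e\bI$, and choose $g_\xi$ with $W_{v,1}(g_\xi)\neq0$. Put $R_\xi(g)=W_v(g)/W_v(g_\xi)$. For $x$ in a dense open subset of $T$, the specialisation of $R_\xi$ at $x$ is the unique element of $eW(\xi_x,\theta^{-1})$ equal to $1$ at $g_\xi$. So $R_\xi$ is $\mathfrak S$-invariant, its values lie in the local ring of $A_\lambda$ at $\xi$, and any two functions $R_\xi$, $R_{\xi'}$ are proportional over $\Frac(A_\lambda)$.

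The values of $R_\xi$ lie in $W_v(g_\xi)^{-1}B$, so they span a finitely generated $A_\lambda$-module. Its localisation at $\xi'$ is generated by $R_\xi(g_{\xi'})$. As $A_\lambda$ is factorial, this module is principal. Dividing $R_\xi$ by a generator, we get an $A_\lambda$-valued function which, at every $\xi'$, is a local unit times $R_{\xi'}$. Its specialisations are the required generators. Finally $W_{\chi_y\xi}=a(\xi,y)\chi_yW_\xi$, where $a$ is regular and nowhere zero on $\lambda\times\C^*$, and $a(\xi,1)=1$. Hence $a=y^k$.
\end{proof}

Apply the lemma to a projector $e$ onto a line of $\sigma_\lambda$, choose $g_\lambda\in G_m^{(-k)}$, and put
$$W_\xi^0=g_\lambda W_\xi.$$
Then $(W_\xi^0)$ is a regular family, and $W_\xi^0$ generates $W(\xi,\theta^{-1})$. It spans the image of the idempotent $e_\lambda=g_\lambda eg_\lambda^{-1}$. On the unramified component we choose the normalised spherical functions, which form a regular family by Shintani's formula \cite{S}. These choices are now fixed, independently of $\pi$.

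The next lemma is not used in the proofs of Theorems \ref{A} and \ref{B}, or of Corollary \ref{corformule}.

\begin{LM}\label{newfamily}
On a component of $G_n$ of conductor $c$, there is a regular family $(W_\xi^{ess})$ of $K_n(c)$-invariant functions which satisfy (\ref{formule}).
\end{LM}
\begin{proof}
By \cite{JPS} and \cite{J}, the idempotent of $K_n(c)$ has rank one on the generic members, hence on all members. Let $W_\xi$ be given by Lemma \ref{section}. By \cite{M}, the restriction of $W_\xi$ to $G_{n-1}$ is $W_\xi(1)$ times the function (\ref{formule}) when $\xi$ is generic, hence for all $\xi$ by regularity. This restriction is nonzero, so $\xi\mapsto W_\xi(1)$ is a unit, and we divide by it.
\end{proof}

\section{Jacquet modules, deformations and projective modules}

We first prove two lemmas on representations of finite length. We then attach to each component a projective module, on which the regular functions of the component can be made to act.

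\subsection{Two lemmas on representations of finite length}

The first lemma is a variant of a standard step in the Langlands classification.

\begin{LM}\label{quotient}
Let $\xi$ be of Langlands' type, and let $V$ be a representation of finite length, all of whose composition factors occur in $\xi$. Suppose that $Q(\xi)$ occurs once in $V$ and is its only irreducible quotient. Then $V$ is a quotient of $\xi$.
\end{LM}
\begin{proof}
Group the segments with the same real part, to write $\xi=\tau_1\times\dots\times\tau_h$ with $\tau_j$ irreducible and with real parts $a_1>\dots>a_h$. Let $\br$ be the Jacquet functor for the corresponding Levi subgroup. Let $\br'$ be its generalised eigenspace for the central character of $\tau=\tau_1\otimes\dots\otimes\tau_h$. This is an exact functor.

In (\ref{geom}), a nonempty $\D_{i1}$ has real part at most $a_1$, with equality only if it is a whole segment of $\tau_1$. So in a graded piece which contributes to $\br'(\xi)$, the first factor is $\tau_1$. Repeating the argument gives $\br'(\xi)=\tau$. By adjunction $\br'(Q(\xi))\neq0$. Hence $\br'$ kills the other composition factors of $\xi$, and $\br'(V)\to\br'(Q(\xi))=\tau$ is an isomorphism. The inclusion of $\tau$ in $\br(V)$ then gives a map $\xi\to V$ whose composite with $V\to Q(\xi)$ is nonzero. It is surjective, as $V$ has a unique maximal submodule.
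\end{proof}

The second lemma says that the generic factor at a general reducibility point does not deform transversally to the reducibility hypersurface.

\begin{LM}\label{deform}
Let $\D_1,\dots,\D_t$ be segments such that $\D_1$ precedes $\D_2$, and such that the cuspidal lines of $\D_2,\dots,\D_t$ are pairwise distinct. Put
$$\tau=(\D_1\cap\D_2)\times(\D_1\cup\D_2)\times\D_3\times\dots\times\D_t.$$
Let $V$ be the product, in any order and over the ring $\C[\e]/(\e^2)$, of $\chi_{1+\e}\D_1,\D_2,\dots,\D_t$. If $\overline V$ is a quotient of $V$ over this ring, all of whose composition factors are isomorphic to $\tau$, then $\e\overline V=0$.
\end{LM}
\begin{proof}
Write $\D=\D_1\cup\D_2$ and $\D'=\D_2\setminus\D_1$. An empty intersection is omitted from the notation. Let $\br'$ be the direct summand of $\br$ with the cuspidal support of $(\D_1\cap\D_2)\otimes\D\otimes\D_3\otimes\dots\otimes\D_t$. In a graded piece (\ref{geom}) with this support, the lowest element of $\D_1$ lies in the second factor, hence so does the whole segment which contains it. Therefore
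$$\br'(\tau)=(\D_1\cap\D_2)\otimes\D\otimes\D_3\otimes\cdots,\qquad\br'(V)=(\D_1\cap\D_2)\otimes V'\otimes\D_3\otimes\cdots,$$
where $V'$ is the product of $\chi_{1+\e}\D_1$ and $\D'$ in some order. So $\br'(\overline V)$ comes from a quotient $\overline V{}'$ of $V'$ whose composition factors are all $\D$. As $\br'$ is exact and $\br'(\tau)\neq0$, it suffices to show that $\e\overline V{}'=0$.

Twist $V'$ and $\overline V{}'$ by $\chi_{1-b\e}$, with $b=\deg\D_1/\deg\D$. This does not change their composition factors, and the centre now acts on them by the central character of $\D$. By Casselman's criterion (\cite{C}, Theorem 4.4.6), $\overline V{}'$ is essentially square integrable. It is thus unitarisable up to a twist, hence semisimple.

Now take $\br$ for $G_{\deg\D_1}\times G_{\deg\D'}$. The module $\br(\overline V{}')$ is a direct sum of copies of $\D_1\otimes\D'$, so the central element $(1,\w)$ acts on it by a scalar $\omega\in\C^*$. It is also a quotient of the summand of $\br(V')$ with the same cuspidal support. This summand is $\chi_{1+(1-b)\e}\D_1\otimes\chi_{1-b\e}\D'$, on which $(1,\w)$ acts by $\omega(1-b\deg(\D')\e)$. Hence $\e$ kills $\br(\overline V{}')$. Since $\br(\D)\neq0$, it kills $\overline V{}'$.
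\end{proof}

\subsection{The projective module attached to a component}

The endomorphism rings of the modules $ind_K^G(\sigma_\lambda)$ are studied in \cite{Py}. The following variant of these modules is more convenient for us, because the Bernstein centre of a Levi subgroup acts on it.

\begin{prop}\label{proj}
For each component $\lambda$, there is a finitely generated projective representation $P_\lambda$ with the following properties.

a) Let $V$ be the product, in any order, of the segments of a member of a component $\mu$. Then $\Hom_G(P_\lambda,V)$ has dimension one if $\mu=\lambda$. It is zero if $\mu\neq\lambda$ and $d(\mu)\geq d(\lambda)$.

b) If $\xi\in\lambda$, then $Q(\xi)$ is the only composition factor of $\xi$ on which $\Hom_G(P_\lambda,-)$ is nonzero.

c) For each $a\in A_\lambda$, there is an endomorphism $a_P$ of $P_\lambda$ such that $u\circ a_P=a(\xi)u$ for all $\xi\in\lambda$ and all $u\in\Hom_G(P_\lambda,\xi)$.
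\end{prop}
\begin{proof}
Let $[\rho_i,\dots,\nu^{l_i-1}\rho_i]$ be the segments of a member $\xi$ of $\lambda$, and let $h=\max l_i$. For $1\leq j\leq h$, let $\lambda_j$ be the component of the product of the $\rho_i$ with $l_i\geq j$. It is a component of some $G_{m_j}$. Let $P_j$ be the representation of $G_{m_j}$ compactly induced from $\sigma_{\lambda_j}$, and put
$$P_\lambda=P_1\times\dots\times P_h.$$
It is finitely generated (\cite{B}). It is projective because
$$\Hom_G(P_\lambda,V)=\Hom_{K_{m_1}\times\dots\times K_{m_h}}(\sigma_{\lambda_1}\otimes\dots\otimes\sigma_{\lambda_h},\br(V)).$$

Let $V$ be as in a). By Proposition \ref{types}, a graded piece (\ref{geom}) contributes to this space exactly when, for each $j$, the nonempty $\D_{ij}$ are cuspidal and are the segments of a member of $\lambda_j$. It then contributes one dimension. For such a piece, add up the indices $j$ of all nonempty $\D_{ij}$. The total is $\sum_jj\,\#\{i:l_i\geq j\}=d(\lambda)$. A segment of $V$ of length $l$ contributes at least $l(l+1)/2$ to this total, with equality only if it occupies the places $1,\dots,l$. Hence $d(\mu)\leq d(\lambda)$. In case of equality the cutting is uniquely determined, and $\mu_j=\lambda_j$ for all $j$, so that $\mu=\lambda$. This cutting does contribute when $\mu=\lambda$, which proves a). Statement b) follows from a) and Proposition \ref{langlands}.

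For $V=\xi$, the $j$-th factor of the contributing piece is the product of the $\nu^{j-1}\rho_i$ with $l_i\geq j$. An element of the Bernstein centre of $G_{m_j}$ acts on $P_j$, hence on $P_\lambda$. It acts on $\Hom_G(P_\lambda,\xi)$ by its value on that factor. Fix a class of cuspidal representations modulo unramified twists, and $k\in\Z$. The sum of the $k$-th powers of the coordinates of the members of the cuspidal support which lie in this class is an element of the Bernstein centre (\cite{B}). So c) holds for $a=\sum y_i^k$, where $y_i$ is the coordinate of $\rho_i$, and the sum is over the $\rho_i$ in the class with $l_i\geq j$. Taking differences, we get the same sums over $l_i=j$. These generate $A_\lambda$, and the $a$ for which c) holds form a subalgebra.
\end{proof}

\section{Construction of the essential Whittaker functions}

We prove Theorem \ref{A} for any module with an $L$-factor, and then turn to test vectors.

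\subsection{Characterisation of the Kirillov model}

In this subsection, $M\subset\cL_m$ is a $G$-submodule with $L$-factor $1/E$. Let $M'\supset M$ be the $G$-module of those $\varphi\in\cL_m$ such that $E(\chi_X\xi)\Psi(\varphi,W',X)$ is a Laurent polynomial for all irreducible tempered $\xi$ and all $W'\in W(\xi,\theta^{-1})$. We want to show that $M'=M$.

\begin{LM}\label{poly}
In any chart, for $\varphi\in M'$ and $v\in\bI$, the series $E(\chi_X\xi_x)\Psi(\varphi,W_{v,x},X)$, as a function of $x$, belongs to $B[X^{\pm1}]$.
\end{LM}
\begin{proof}
Its coefficients belong to $B$. The $x$ for which all the $\chi_{x_i}\D_i$ are unitary form a coset of the maximal compact subgroup of $T$. At each point of this coset, almost all coefficients vanish. A nonzero element of $B$ vanishes only on a subset of measure zero of the coset. So only finitely many coefficients are nonzero.
\end{proof}

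Evaluating at $X=1$ and using (\ref{equiv}), we obtain a $G$-equivariant map $\bZ:M'\to\bI^\vee$. Its fibre at $x=1$ is the map
$$Z_\xi:M'\to W(\xi,\theta^{-1})^\vee\simeq\xi^\vee,\qquad Z_\xi(\varphi)(W')=\big[E(\chi_X\xi)\Psi(\varphi,W',X)\big]_{X=1}.$$
By Definition \ref{dfL}, $Z_\xi$ is nonzero on $M$. We write $Z_\lambda(\varphi)$ for the family of the $Z_\xi(\varphi)$, where $\xi$ runs through the \emph{generic} members of $\lambda$. The ring $A_\lambda$ acts on such families. By (\ref{equiv}), $Z_\lambda(\varphi)=0$ if and only if $\Psi(\varphi,W',X)=0$ for all generic $\xi\in\lambda$ and all $W'\in W(\xi,\theta^{-1})$. For a given $\varphi$, this holds for all but finitely many $\lambda$.

The map $\xi\mapsto\tilde\xi$ is an isomorphism of $\lambda$ onto a component $\tilde\lambda$, and it preserves $d$. Let $M_\lambda$ be the sum of the images of all maps $P_{\tilde\lambda}\to M$. Proposition \ref{proj} a) gives
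\begin{equation}\label{triangular}
Z_\mu(M_\lambda)=0\quad\text{if }\mu\neq\lambda\text{ and }d(\mu)\geq d(\lambda).
\end{equation}
Composing the maps $P_{\tilde\lambda}\to M$ with the endomorphisms of Proposition \ref{proj} c), we get
\begin{equation}\label{stable}
A_\lambda Z_\lambda(M_\lambda)=Z_\lambda(M_\lambda).
\end{equation}
Finally, for $\xi\in\lambda$, the nonzero module $Z_\xi(M)$ contains the socle $Q(\tilde\xi)$ of $\xi^\vee$. By Proposition \ref{proj} b) and projectivity,
\begin{equation}\label{nonzero}
Z_\xi(M_\lambda)\neq0\quad\text{for all }\xi\in\lambda.
\end{equation}

\begin{prop}\label{key}
Let $\varphi\in M'$, and suppose that $Z_\mu(\varphi)=0$ whenever $d(\mu)>d(\lambda)$. Then $Z_\lambda(\varphi)\in Z_\lambda(M_\lambda)$.
\end{prop}
\begin{proof}
By (\ref{stable}), the $a\in A_\lambda$ such that $aZ_\lambda(\varphi)\in Z_\lambda(M_\lambda)$ form an ideal. We fix $\xi\in\lambda$, and we look for an element of this ideal which does not vanish at $\xi$. We work in the chart at $\xi$, and write $P=P_{\tilde\lambda}$. By (\ref{nonzero}), there is a map $P\to M$ whose composite $u:P\to\bI^\vee$ with $\bZ$ has a nonzero fibre $u_1$. Let $K'\subset K$ be an open subgroup which fixes $\varphi$, and let $r=\dim\xi^{K'}$. Let $R$ be the local ring of $T$ at $1$, and $\m$ its maximal ideal. Put
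$$D=R\,u(P)\subset\bI_R^\vee=\bI^\vee\otimes_BR.$$

\emph{Step 1. The $R$-module $D^{K'}$ is generated by $r$ elements.} The representation $V=D/\m D$ is admissible and is a quotient of $P$, so it has finite length. Let $K''$ be a compact open subgroup under which all its composition factors have nonzero fixed vectors. By the Artin-Rees lemma, $(\m^k\bI_R^\vee\cap D)^{K''}\subset\m D^{K''}$ for large $k$. So the Hecke module $V^{K''}$ is a subquotient of $(\bI_R^\vee/\m^k\bI_R^\vee)^{K''}$. It follows that all composition factors of $V$ occur in $\xi^\vee$, hence in $\tilde\xi$.

As $P$ is finitely generated and projective, $\Hom_G(P,-)$ is a direct summand of a finite sum of functors of invariants under compact open subgroups. Hence $\Hom_G(P,\bI_R^\vee)$ is a finitely generated $R$-module, whose fibre is the line $\Hom_G(P,\xi^\vee)=\C u_1$. By Nakayama's lemma it equals $Ru$. Thus $\Hom_G(P,D)=Ru$, and $\Hom_G(P,V)=Ru/\m u$ is a line. By Proposition \ref{proj} b), $Q(\tilde\xi)$ occurs once in $V$. As $V$ is a quotient of $P$, it has no other irreducible quotient. Lemma \ref{quotient} shows that $V$ is a quotient of $\tilde\xi$, so $\dim V^{K'}\leq r$. Nakayama's lemma concludes this step.

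We can choose the generators $n_1,\dots,n_r$ in $u(P)^{K'}$, so that $n_l=\bZ(\varphi_l)$ with $\varphi_l\in M_\lambda$. There is a Zariski open neighbourhood $T_0$ of $1$ over which they generate $(Bu(P))^{K'}$, and on which $u_x\neq0$. If $x\in T_0$ and $I_x$ is irreducible, then $u_x$ is surjective, so the $n_l(x)$ form a basis of $(I_x^\vee)^{K'}$. Therefore
\begin{equation}\label{expansion}
\bZ(\varphi)=\sum_{l=1}^rb_l\,\bZ(\varphi_l),\qquad b_l\in\Frac(B),
\end{equation}
and the $b_l$ are regular at all such $x$.

\emph{Step 2. The $b_l$ belong to $R$.} Suppose not. As $T$ is smooth, one of them, say $b_1$, has a pole along an irreducible hypersurface $Y$ passing through $1$. By the above, $Y$ lies in the reducibility locus of $I_x$, which is a finite union of hypersurfaces $x_i/x_j=\text{constant}$. So $Y=\{x_i=x_j\}$ for some $i<j$ such that $\D_i$ and $\D_j$ are linked. Since $\xi$ is of Langlands' type, $\D_j$ precedes $\D_i$.

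For $x\in Y$, consider the curve, transversal to $Y$ and with parameter $\e$, obtained by replacing $x_i$ by $x_i/(1+\e)$. Avoiding countably many proper closed subsets of $Y$, we choose $x\in Y\cap T_0$ with two properties. First, $b_1$ restricts to a rational function on this curve with a pole at $\e=0$. Second, the segments $\chi_{x_k}\D_k$, for $k\neq i$, lie on pairwise distinct cuspidal lines.

Then $I_x\simeq\xi_x$, because unlinked segments commute. By Proposition \ref{langlands} and the uniqueness of the Whittaker functional, $I_x$ has length two. Its only proper nonzero submodule is the generic representation $\tau$ obtained by taking the union and the intersection of the two linked segments. Hence $u_x(P)$ contains the orthogonal $\tau^\perp\subset I_x^\vee$. Moreover $d(\tau)>d(\lambda)$, so the hypothesis on $\varphi$ gives
$$\bZ(\varphi)(x)\in\tau^\perp\subset u_x(P).$$

Let $O$ be the local ring of the curve at $\e=0$. Let $D_O$ be the $O$-span of the image of $u(P)$ in $\bI_O^\vee=\bI^\vee\otimes_BO$, and put $C=\bI_O^\vee/D_O$. Then $C/\e C$ is $0$ or $\tau^\vee$, so all composition factors of $C/\e^2C$ are isomorphic to $\tau^\vee$. As $\D_i^\vee$ precedes $\D_j^\vee$, Lemma \ref{deform} applies to $C/\e^2C$, and gives $\e C=\e^2C$. By Nakayama's lemma, applied to the invariants under each compact open subgroup, $\e C=0$.

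So $D_O$ is the full preimage of $u_x(P)$ in $\bI_O^\vee$, and it contains the image of $\bZ(\varphi)$. The $O$-module $D_O^{K'}$ has rank $r$ and is generated by the images of the $n_l$, which are therefore a basis. Restricting (\ref{expansion}) to the curve, we find that $b_1$ restricts to an element of $O$. This is a contradiction.

\emph{Step 3. Descent to $\lambda$.} Choose $b\in B$ such that all the $bb_l$ lie in $B$, such that $b(1)\neq0$, and such that $b$ vanishes at the other points of the $\mathfrak S$-orbit of $1$. When $I_x$ is irreducible, it is identified with $W(\xi_x,\theta^{-1})$, and (\ref{expansion}) gives
$$b(x)Z_{\xi_x}(\varphi)=\sum_l(bb_l)(x)Z_{\xi_x}(\varphi_l).$$
Replace $x$ by $wx$, which does not change $\xi_x$, and sum over $w\in\mathfrak S$. We obtain $aZ_\lambda(\varphi)=\sum_la_lZ_\lambda(\varphi_l)$, with $a$ and the $a_l$ in $A_\lambda$, and $a(\xi)\neq0$. By (\ref{stable}), this is what we wanted.
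\end{proof}

Our main result follows. Theorem \ref{A} is the case $M=\cK_m(\pi)$.

\begin{thm}\label{main}
Let $M$ be a $G_m$-submodule of $\cL_m$ with $L$-factor $1/E$. A function $\varphi\in\cL_m$ belongs to $M$ if and only if $E(\chi_X\xi)\Psi(\varphi,W',X)\in\C[X^{\pm1}]$ for all irreducible tempered $\xi$ and all $W'\in W(\xi,\theta^{-1})$.
\end{thm}
\begin{proof}
Let $M'_k$ be the set of $\varphi\in M'$ such that $Z_\mu(\varphi)=0$ whenever $d(\mu)>k$. We have $M'_k=M'$ for $k\geq m(m+1)/2$, and $M'_0=0$ by Proposition \ref{complete}. Let $\varphi\in M'_k$. There are finitely many $\lambda$ with $d(\lambda)=k$ and $Z_\lambda(\varphi)\neq0$. For each of them, Proposition \ref{key} gives $\varphi_\lambda\in M_\lambda$ with $Z_\lambda(\varphi_\lambda)=Z_\lambda(\varphi)$. By (\ref{triangular}), $\varphi-\sum\varphi_\lambda$ belongs to $M'_{k-1}$. Hence $M'_k\subset M$ by induction on $k$.
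\end{proof}

\subsection{Essential Whittaker functions for ramified twists}

Let $M$ still have $L$-factor $1/E$, let $\varphi\in M$, and let $(W_\xi)$ be a regular family on $\lambda$. The argument of Lemma \ref{poly} shows that the function $z:\xi\mapsto Z_\xi(\varphi)(W_\xi)$ belongs to $A_\lambda$. By (\ref{equiv}),
\begin{equation}\label{zeta}
E(\chi_X\xi)\Psi(\varphi,W_\xi,X)=z(\chi_X\xi).
\end{equation}
For the family $(W_\xi^0)$, we denote this function by $z_\lambda(\varphi)$.

\begin{prop}\label{onto}
The map $(z_\lambda)_\lambda:M\to\bigoplus_\lambda A_\lambda$ is surjective.
\end{prop}
\begin{proof}
The generic members of $\lambda$ are dense, so $z_\lambda(M_\lambda)$ is an ideal of $A_\lambda$ by (\ref{stable}). It has no zero, by (\ref{nonzero}) and because $W_\xi^0$ generates $W(\xi,\theta^{-1})$. Hence it is $A_\lambda$. By (\ref{triangular}), $z_\mu(M_\lambda)=0$ if $\mu\neq\lambda$ and $d(\mu)\geq d(\lambda)$. By induction on $d(\lambda)$, the image contains each summand $A_\lambda$.
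\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Lambda_m$ be the finite set of components of $G_m$ of conductor at most $c$. For $W\in W(\pi,\theta)$ and $\lambda\in\Lambda_m$, write $z_\lambda(W)=z_\lambda(\nu^{(m-n)/2}W_{|G_m})$. By (\ref{zeta}), we want $z_\lambda(W)=1$ for all $m<n$ and all $\lambda\in\Lambda_m$.

Let $2\leq k<n$. We claim that any $W$ can be modified, without changing its restriction to $G_{k-1}$, so that $z_\lambda(W)=0$ for all $\lambda\in\Lambda_k$. Translation by $\left(\begin{smallmatrix}I_k&y\\&1\end{smallmatrix}\right)\in G_{k+1}$ multiplies $W(g)$ by $\theta(\eta gy)$, for $g\in G_k$. By Fourier inversion, we can thus multiply $W_{|G_k}$ by $\Phi(\eta g)$, for any $\Phi\in C_c^\infty(F^k)$. Let $K'\subset K_k$ be an open subgroup which fixes $W$ and the families $(W_\xi^0)$ of the components in $\Lambda_k$. Take $\Phi$ supported in $\eta K'$, with mean value zero on this orbit, and with $\Phi(\eta)=1$. Then $\Phi(\eta g)=1$ on $G_{k-1}$, and averaging over $K'$ shows that the integrals against these families vanish. This proves the claim.

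We now argue by descending induction on $m$. Suppose that $z_\lambda(W)=1$ for $\lambda\in\Lambda_k$ and $m<k<n$. By Proposition \ref{onto}, there is $W_1$ with $z_\lambda(W_1)=1-z_\lambda(W)$ for $\lambda\in\Lambda_m$. Apply the claim to $W_1$ for $k=m+1,\dots,n-1$, in this order. Then $W+W_1$ has the required property for $m\leq k<n$.
\end{proof}

When all segments of $\lambda$ are cuspidal, there is also a uniqueness statement and a formula. Let $\lambda$ be such a component of $G_{n-1}$, and put $e_\lambda^*(g)=e_\lambda(g^{-1})$. Say that $\varphi\in\cL_{n-1}$ is \emph{of type $\lambda$} if $e_\lambda^*\varphi=\varphi$. We have $\Psi(e_\lambda^*\varphi,W',X)=\Psi(\varphi,e_\lambda W',X)$, and $e_\lambda$ kills the members of all other components. By Proposition \ref{complete}, a function of type $\lambda$ is thus determined by its series against the $W_\xi^0$, $\xi\in\lambda$. Applying Proposition \ref{onto} to $\cS_{n-1}$, we get for each $a\in A_\lambda$ a unique $\varphi_a\in\cS_{n-1}$ of type $\lambda$ with
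$$\Psi(\varphi_a,W_\xi^0,X)=a(\chi_X\xi)\quad\text{for all }\xi\in\lambda.$$
The linear map $a\mapsto\varphi_a$ does not depend on $\pi$.

\begin{cor}\label{corformule}
Let $\pi$ be of Langlands' type of $G_n$, let $\lambda$ be as above, and write $L(\pi,\xi,s)=\sum_{k\geq0}L_k(\xi)X^k$ with $L_k\in A_\lambda$. There is a unique $W_{\pi,\lambda}\in W(\pi,\theta)$ whose restriction to $G_{n-1}$ is of type $\lambda$, and such that $I(W_{\pi,\lambda},W_\xi^0,s)=L(\pi,\xi,s)$ for all $\xi\in\lambda$. It satisfies
$$W_{\pi,\lambda}(\diag(g,1))=\nu(g)^{1/2}\sum_{k\geq0}\varphi_{L_k}(g).$$
For the unramified component, this is Formula (\ref{formule}).
\end{cor}
\begin{proof}
As $L_k(\chi_y\xi)=y^kL_k(\xi)$, the uniqueness of $\varphi_{L_k}$ shows that it is supported in $G_{n-1}^{(k)}$. So $\varphi=\sum\varphi_{L_k}$ belongs to $\cL_{n-1}$. Its series against $W(\xi,\theta^{-1})$ are constant multiples of $L(\pi,\xi,s)$ if $\xi\in\lambda$, and are zero otherwise. By Theorem \ref{A}, $\varphi\in\cK_{n-1}(\pi)$. Uniqueness holds because an element of $W(\pi,\theta)$ is determined by its restriction to $G_{n-1}$.

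In the unramified case, Cauchy's identity gives $L_k(\xi)=\sum_{|\kappa|=k}s_\kappa(\alpha(\pi))s_\kappa(\alpha(\xi))$. By Shintani's formula, $\varphi_{s_\kappa}$ is supported on $N_{n-1}\w^\kappa K_{n-1}$, and takes the value $\delta_{n-1}^{1/2}(\w^\kappa)$ at $\w^\kappa$. Finally $\delta_n=\nu\delta_{n-1}$ on the diagonal torus of $G_{n-1}$.
\end{proof}

The next corollary gives the true $L$-factor in the situation where \cite{BKL} gives the naive one.

\begin{cor}\label{cornew}
Let $\pi$ be of Langlands' type of $G_n$, and let $\xi$ be a generic representation of $G_m$, with $m<n$. There is $W\in W(\pi,\theta)$ such that $I(W,W_\xi^{ess},s)=L(\pi,\xi,s)$.
\end{cor}
\begin{proof}
Let $f$ be the number of $y$ with $\chi_y\xi\simeq\xi$. Multiplication by these $\chi_y$ preserves $W(\xi,\theta^{-1})$. So this space is the direct sum of $f$ nonzero $G^0$-modules $V_i$, where $V_i$ consists of the functions supported on the $G_m^{(k)}$ with $k\equiv i$ modulo $f$. By Clifford theory, $\xi_{|G^0}$ is semisimple and its commutant has dimension $f$, so $V_0$ is irreducible. Both $W_\xi^0$ and $W_\xi^{ess}$ lie in $V_0$, as they are members of regular families. Hence $W_\xi^0=\sum c_jg_jW_\xi^{ess}$ with $c_j\in\C$ and $g_j\in G^0$. If $W_1$ is given by Theorem \ref{B}, take $W=\sum c_jg_j^{-1}W_1$.
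\end{proof}

\begin{rem}\label{counter}
Here $W$ cannot always be chosen independently of $\xi$ in its component. Let $\chi$ be a ramified character of $F^*$, let $\rho$ be a cuspidal representation of $G_2$, and let $\pi=\chi^{-1}\times\rho$. Suppose that $I(W,W_\xi^{ess},s)=L(\pi,\xi,s)$ for all generic $\xi$ in the component of $\chi\times\chi$. By regularity, this also holds for $\xi=\nu^{1/2}\chi\times\nu^{-1/2}\chi$, where $L(\pi,\xi,s)$ has a pole at $s=1/2$. But the submodule $\D=[\nu^{-1/2}\chi,\nu^{1/2}\chi]$ has the same conductor as $\xi$, so $W_\xi^{ess}\in W(\D,\theta^{-1})$. As $L(\pi,\D,s)=(1-q^{-1/2}X)^{-1}$ has no pole at $s=1/2$, this is absurd.
\end{rem}

\subsection{The case of equal rank}

Now $m=n$. Proposition \ref{onto} gives a finite sum of functions $W(g)\Phi(\eta g)$, and we have to replace it by a single one. For $n\geq2$, let $H=SL(n,F)$, and let $U\subset H$ be the root subgroup of the entry $(1,2)$. If $J$ is a group acting on $V$, we write $V(J)$ for the span of the vectors $gv-v$, with $g\in J$ and $v\in V$.

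\begin{LM}\label{adding}
Let $n\geq2$, let $V_1,V_2,V_3$ be smooth $G^0$-modules, and let $z$ be a $G^0$-invariant trilinear map from $V_1\times V_2\times V_3$ to a vector space. Let $\mathfrak b$ be the span of $z(V_1(H)\times V_2(H)\times V_3(H))$. Then the set of values of $z$ is stable under translation by $\mathfrak b$.
\end{LM}
\begin{proof}
Call a triple $(w_1,w_2,w_3)$ \emph{oscillating} if some compact open subgroup $U_0$ of $U$ acts on the $w_i$ by three nontrivial characters whose product is trivial. Let $(v_1,v_2,v_3)$ be any triple. Translating $(w_1,w_2,w_3)$ by a large power of $\diag(\w,\w^{-1},1,\dots,1)$ does not change the value of $z$ on it, and makes $U_0$ so small that it fixes the $v_i$. Then
$$z(v_1+w_1,v_2+w_2,v_3+w_3)=z(v_1,v_2,v_3)+z(w_1,w_2,w_3),$$
since $U_0$ acts by a nontrivial character on each of the six mixed tensors. It remains to show that, if $v_i\in V_i(H)$ for all $i$, then $z(v_1,v_2,v_3)$ is a sum of values of $z$ on oscillating triples.

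Let $K'$ be a compact open subgroup which fixes the $v_i$, and let $e_{K'}$ be the averaging operator. The group generated by $K'$ and $U$ contains $H$. So a $K'$-invariant linear form on $V_1$ which vanishes on $V_1(U)$ vanishes at $v_1$. Hence $v_1=e_{K'}v_1'$ for some $v_1'\in V_1(U)$, and $z(v_1,v_2,v_3)=z(v_1',v_2,v_3)$. Doing the same for $v_2$ and then for $v_3$, with smaller subgroups $K'$, we may assume that $v_i\in V_i(U)$ for all $i$. Then the $v_i$ have average zero under a large compact open subgroup $U_0$ of $U$, so they are sums of eigenvectors for nontrivial characters of $U_0$. Only the triples of characters with trivial product contribute to $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose first that $\pi$, or the members of $\lambda$, are twists of unramified representations by a character. This includes the case $n=1$. We follow the computation of \cite{Ki}. Twisting $\pi$ and $\lambda$ by inverse characters, we may assume that one of them is unramified. Let $c$ be the conductor of the other. Take $W=W_\pi^{ess}$ and $W'_\xi=W_\xi^{ess}$, as in Lemma \ref{newfamily}. If $c=0$, the characteristic function $\Phi$ of $\oo^n$ works (\cite{JS}, see Section 1.5 of \cite{M}). If $c>0$, let $\Phi$ be the characteristic function of $\eta K_n(c)$. Up to a positive constant independent of $\xi$, the integral is then
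$$\int_{N_{n-1}\backslash G_{n-1}}(WW'_\xi)(\diag(g,1))\,\nu(g)^{s-1}dg=\sum_\kappa s_\kappa(\alpha(\pi))s_\kappa(\alpha(\xi))X^{|\kappa|},$$
the sum being over the partitions with at most $n-1$ parts. One of $\alpha(\pi)$ and $\alpha(\xi)$ has at most $n-1$ elements, so this is $L(\pi,\xi,s)$ by Cauchy's identity.

We now exclude these cases. Let $V_1=W(\pi,\theta)$ and $V_3=C_c^\infty(F^n)$. Let $V_2$ be the span of the $G^0$-translates of the family $(W_\xi^0)_{\xi\in\lambda}$. It consists of regular families. Let $z:V_1\times V_2\times V_3\to A_\lambda$ be the invariant trilinear map given by (\ref{zeta}). We must show that $1$ is a value of $z$. By Proposition \ref{onto}, it is a sum of values.

We have $V_1(H)=V_1$, because $Q(\pi)$ is not a character. We have $V_2(H)=V_2$, because $V_2$ is generated by a conjugate of $\sigma_\lambda$, which is not of the form $\chi\circ\det$. Finally, $V_3(H)$ is the space of $\Phi$ with $\Phi(0)=\int\Phi=0$, so $G^0$ acts trivially on $V_3/V_3(H)$. Hence, modulo the space $\mathfrak b$ of Lemma \ref{adding}, the map $z$ factors through
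$$(V_1\otimes V_2)_{G^0}\otimes V_3/V_3(H).$$
We claim that the first factor has dimension at most one. Granting this, every element of this space is the image of a pure tensor. So $1$ is congruent modulo $\mathfrak b$ to a value of $z$, and Lemma \ref{adding} ends the proof.

The dual of $(V_1\otimes V_2)_{G^0}$ is $\Hom_{G^0}(V_2,\pi^\vee)$. As $V_2$ is generated by a conjugate of $\sigma_\lambda$, the dimension of this space is at most the multiplicity of $\sigma_\lambda$ in $\pi^\vee$. Suppose that it contains a nonzero map $h$, and let $\mu$ be the component of $\tilde\pi$. Then $\sigma_\lambda$ occurs in the members of $\mu$. On the other hand, the sum of the $G$-translates of $h(V_2)$ contains the socle $Q(\tilde\pi)$ of $\pi^\vee$, hence contains $\sigma_\mu$. Each of these translates is $K$-stable, as $G^0$ is normal in $G$. So $V_2$ contains a conjugate of $\sigma_\mu$, and $\sigma_\mu$ occurs in the members of $\lambda$. Proposition \ref{types} now gives $\mu=\lambda$, so that $\sigma_\lambda$ has multiplicity one in $\pi^\vee$. This proves the claim.
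\end{proof}

\end{document}
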